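# Semicanonical bases, microlocal monodromy, and counterexamples to a conjecture of Lusztig

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig conjectured in 1997 that the semicanonical basis of the group algebra of a Weyl group is the basis defined by characteristic cycles. We disprove this in types $B_n$ ($n\ge3$), $C_n$ ($n\ge4$), $D_n$ ($n\ge6$), $E_7$, $E_8$ and $F_4$. The same identity fails for a quiver of type $D_6$. We also prove the formula that replaces it, for all Weyl groups and Dynkin quivers: the semicanonical coordinates of the canonical basis are, up to sign, traces of monodromy on Morse groups. This proves one of the two inclusions in a conjecture of Geiss, Leclerc and Schröer.

## 1. The problem and the results

### 1.1. Setting

We work over $\mathbb C$ and treat two situations together. In each, a group $H$ acts on a smooth variety $X$ with finitely many orbits and connected stabilizers. Let $\mathcal F$ be the space of $H$-invariant functions on $X$, and let $\Lambda=\bigcup_O T^*_OX$ be the union of the conormal bundles of the orbits.

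Each *word* $\nu$ gives a smooth variety $Y_\nu$ and a proper equivariant map $\pi:Y_\nu\to X$. For $(x,\xi)\in\Lambda$ it also gives a closed subset $Y_\nu(x,\xi)\subset\pi^{-1}(x)$.

**(W) Weyl groups.** Let $G$ be semisimple, $X$ its variety of Borel subgroups, and $H=B$ a Borel subgroup. Then $\mathcal F=\mathbb C[W]$, where $w$ is the characteristic function of its Schubert cell, and $G\times^B\Lambda$ is the Steinberg variety.

A word is a sequence $(i_1,\dots,i_l)$ of indices of simple reflections. The Bott–Samelson variety $Y_\nu$ consists of the galleries $(B=B_0,B_1,\dots,B_l)$ in which $B_{k-1}$ and $B_k$ lie in a minimal parabolic $P_k$ of type $i_k$. The map $\pi$ records $B_l$. A gallery ending at $x$ belongs to $Y_\nu(x,\xi)$ if $\xi\in\mathfrak g^*\cong\mathfrak g$ lies in the nilradical of every $\mathfrak p_k$.

**(Q) Dynkin quivers.** Let $X$ be the space of representations of a Dynkin quiver on a graded space $V$, and let $H=\prod GL(V_i)$. Then $\mathcal F$ is a weight space of $U(\mathfrak n)$. A covector $\xi$ is a representation of the opposite quiver, and $\Lambda$ is the variety of modules over the preprojective algebra.

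A word is a sequence $(i_1^{a_1},\dots,i_l^{a_l})$. A graded flag $0=F^0\subset\dots\subset F^l=V$ has type $\nu$ if $F^k/F^{k-1}$ has dimension $a_k$ and is concentrated at the vertex $i_k$. The variety $Y_\nu$ consists of the pairs $(x,F)$ with $F$ an $x$-stable flag of type $\nu$. The set $Y_\nu(x,\xi)$ consists of the flags stable under both $x$ and $\xi$.

In both cases Lusztig [Lu97, Lu91, Lu00] considers the span of the functions $(x,\xi)\mapsto\chi(Y_\nu(x,\xi))$ on $\Lambda$. Restriction to $\xi=0$ maps this span isomorphically onto $\mathcal F$. The span has a basis indexed by the orbits, whose $O$-th member has generic value $1$ on $T_O^*X$ and generic value $0$ on the other conormal bundles. Its image $(\sigma_O)$ in $\mathcal F$ is the **semicanonical basis**. Thus the functions $\theta_\nu(x)=\chi(\pi^{-1}(x))$ span $\mathcal F$, and

$$\theta_\nu=\sum_O\chi\big(Y_\nu(x_O,\xi_O)\big)\,\sigma_O,\qquad (x_O,\xi_O)\text{ generic in }T^*_OX.\tag{1}$$

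Let $IC_{O'}$ be the intersection complex of $\overline{O'}$, placed in degree $0$ on $O'$. Let $b_{O'}\in\mathcal F$ be its stalkwise Euler characteristic. These functions form the Kazhdan–Lusztig basis, or the canonical basis, at $q=1$. Define numbers $m$ and $n$ by

$$b_{O'}=\sum_O m_{O,O'}\,\sigma_O,\qquad CC\big(IC_{O'}[\dim O']\big)=\sum_O n_{O,O'}\,\big[\overline{T^*_OX}\big].$$

Let $\mathrm{Eu}_O$ be the local Euler obstruction of $\overline O$. Kashiwara's index theorem says that
$$b_{O'}=\sum_O(-1)^{\dim O'-\dim O}\,n_{O,O'}\,\mathrm{Eu}_O .$$
In case (W), the basis $(\mathrm{Eu}_O)$ is, up to sign conventions, the basis of irreducible components in the top homology of the Steinberg variety [KT].

### 1.2. The conjectures and previous work

Lusztig [Lu97, 4.17] conjectured in case (W) that the semicanonical basis is the one given by characteristic cycles. In the normalization of Deng and Xu [DX], this reads

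$$\sigma_O=\mathrm{Eu}_O\ \text{ for all }O,\quad\text{equivalently}\quad m_{O,O'}=(-1)^{\dim O'-\dim O}\,n_{O,O'}\ \text{ for all }O,O'.\tag{L}$$

For quivers of types $A,D,E$, Geiss, Leclerc and Schröer [GLS, §1.5] conjectured the weaker statement

$$m_{O,O'}\ne0\iff n_{O,O'}\neq0.\tag{S}$$

They showed that the canonical and semicanonical bases coincide exactly in types $A_n$ with $n\le4$. They also checked the Kashiwara–Saito example in type $A_5$.

Deng and Xu [DX] formulated (L) for equioriented quivers of type $A$, as the precise form of (S). They proved it for $A_2$, and reduced type $A$ to a conjecture on Euler characteristics of nearby cycles.

For general quivers, the transition matrix $(m_{O,O'})$ is known to be unitriangular [FLX]. The characteristic cycle map is known to be an algebra isomorphism onto top Borel–Moore homology [He]. These results do not compare $m$ with $n$. I know of no earlier counterexample to (L), and no general proof of either implication in (S).

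### 1.3. Results

The number $n_{O,O'}$ is the dimension of a *Morse group* $M_{O,O'}$. This is a space of vanishing cycles, so it carries a monodromy operator $T$ (see §2).

**Theorem 1.** *For every Weyl group and every Dynkin quiver,*
$$m_{O,O'}=(-1)^{\dim O'-\dim O}\operatorname{tr}\big(T\mid M_{O,O'}\big),$$
*and the eigenvalues of $T$ are roots of unity. Moreover:*

*(a) We have $|m_{O,O'}|\le n_{O,O'}$. In particular the implication "$\Rightarrow$" of (S) holds, and $b_{O'}=\sigma_{O'}$ whenever $IC_{O'}$ has irreducible singular support.*

*(b) The identity (L) holds for a pair $(O,O')$ if and only if $T$ is unipotent on $M_{O,O'}$.*

*(c) In case (Q), both (L) and (S) hold for $(O,O')$ whenever $T^*_OX$ has a dense $H$-orbit. They hold for all pairs in types $A_n$ with $n\le5$.*

**Theorem 2.** *Lusztig's conjecture (L) is false for the Weyl groups of types $B_n$ $(n\ge3)$, $C_n$ $(n\ge4)$, $D_n$ $(n\ge6)$, $E_7$, $E_8$ and $F_4$.*

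**Theorem 3.** *The identity (L) is false for a quiver of type $D_6$ in dimension vector $(2,4,6,6,3,3)$. Hence it is false for suitably oriented quivers of types $D_n$ $(n\ge6)$, $E_7$ and $E_8$.*

These failures do not depend on normalization. By Theorem 1, both $\sigma_O$ and $\mathrm{Eu}_O$ are supported on $\overline O$ and equal $1$ on $O$. So no rescaling or reindexing identifies the two bases.

We do not decide (L) in type $A$ in general, nor the implication "$\Leftarrow$" of (S).

### 1.4. The method

Lemma 4 below resembles the key step in Caldero and Keller's cluster multiplication theorem [CK, Proposition 3]. They fix submodules and ask to which extensions these lift. Calabi–Yau duality identifies the annihilator of the liftable classes with the dual classes that are compatible with the same submodules. Euler characteristics can then be compared one configuration of submodules at a time.

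Our setting involves self-extensions. In case (Q), the normal space to the orbit of $x$ is $\operatorname{Ext}^1(x,x)$. The conormal space is its dual, which is the other summand of the self-extension space of $x$ in the cluster category. An analogous orthogonality says that $Y_\nu(x,\xi)$ is a set of critical points (Lemma 4). Their local problem is linear and ours is not. We evaluate the local contributions by a theorem of A'Campo.

The use of vanishing cycles for this problem is due to Deng and Xu, who take Euler characteristics where we take Lefschetz numbers.

## 2. Standard facts

Fix $(x,\xi)\in T^*_OX$. Choose a small complex submanifold $N$ through $x$ with $T_xX=T_xN\oplus T_xO$. After shrinking, $N$ is transverse to all orbits and meets $O$ only in $x$. Choose a holomorphic function $g$ on $N$ with $g(x)=0$ and $dg_x=\xi|_{T_xN}$.

For an equivariant constructible complex $K$, let $\Phi(K)$ be the stalk of vanishing cycles, normalized by the triangle
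$$\Phi(K)\to K_x\to(\psi_g\,K|_N)_x\to .$$
The monodromy $T$ acts on this triangle, and acts trivially on $K_x$. We use the following facts.

**(F1)** The nearby cycle functor $\psi$ preserves constructibility and commutes with proper direct images, compatibly with $T$. Its stalks are the cohomology of Milnor fibres [KS, §8.6], [Sch].

**(F2)** Suppose that $(x,\xi)$ lies in no $\overline{T^*_{O'}X}$ with $O'\ne O$. Then $\Phi(IC_{O'})$ has cohomology only in degree $\dim O'-\dim O$. This cohomology is the Morse group $M_{O,O'}$, and its dimension is $n_{O,O'}$ [GM], [Sch, Ch. 5]. By the index theorem, $\chi(\Phi(K))$ is therefore the coefficient of $\mathrm{Eu}_O$ in the function $x'\mapsto\chi(K_{x'})$.

**(F3)** Let $f$ be a holomorphic germ at a point $y$ of a complex manifold, with $f(y)=0$. By the monodromy theorem, the eigenvalues of monodromy on the cohomology of the Milnor fibre are roots of unity. By A'Campo's theorem [AC], the Lefschetz number of the monodromy is $0$ if $df_y=0$. The critical point need not be isolated. If $df_y\neq0$, the Milnor fibre is contractible and the Lefschetz number is $1$. For $f=0$ the Milnor fibre is empty, so the same formula holds.

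**(F4)** Each $IC_{O'}$ is, up to shift, a direct summand of some $R\pi_*\mathbb C_{Y_\nu}$. See [Lu91] in case (Q). In case (W), apply the decomposition theorem to a reduced word.

## 3. The trace formula

**Lemma 4.** *A point $y\in\pi^{-1}(x)$ lies in $Y_\nu(x,\xi)$ if and only if $\xi$ annihilates the image of $d\pi_y$.*

*Proof.* In case (W), let $y=(B_k)$. The map
$$P_1\times\dots\times P_l\to Y_\nu,\qquad(g_k)_k\mapsto(g_1\cdots g_k\cdot B_k)_k$$
is a submersion at the identity. Hence $\operatorname{im}d\pi_y=(\mathfrak p_1+\dots+\mathfrak p_l)/\mathfrak b_l$. The annihilator of $\mathfrak p_k$ is its nilradical.

In case (Q), let $y=(x,F)$, and let $X_F\subset X$ be the subspace of representations preserving $F$. The group $H$ is transitive on flags of type $\nu$, so $\operatorname{im}d\pi_y=X_F+T_xO$. The covector $\xi$ kills $T_xO$.

Choose a graded splitting of $F$. As the quiver has no loops, $X_F$ consists of the strictly block upper triangular elements of $X$, and $\xi$ has no diagonal blocks. Under the trace pairing, $\xi$ kills $X_F$ exactly when its strictly lower blocks vanish. This says that $\xi$ preserves $F$. ∎

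Put $Y_N=\pi^{-1}(N)$ and $f=g\circ\pi:Y_N\to\mathbb C$. Since $\pi$ is equivariant, it is transverse to $N$. So $Y_N$ is smooth of dimension $\dim Y_\nu-\dim O$. For $y\in\pi^{-1}(x)$ we have $\operatorname{im}d\pi_y=T_xO\oplus d\pi(T_yY_N)$. Lemma 4 therefore gives

$$Y_\nu(x,\xi)=\{y\in\pi^{-1}(x):df_y=0\}.\tag{2}$$

Write $L(C)=\sum_i(-1)^i\operatorname{tr}(T\mid H^i(C))$.

**Proposition 5.** *For every $(x,\xi)\in\Lambda$ and every word $\nu$,*
$$L\big(\Phi(R\pi_*\mathbb C_{Y_\nu})\big)=\chi\big(Y_\nu(x,\xi)\big).$$

*Proof.* Let $Z=\pi^{-1}(x)$, a projective variety. By (F1), the left side equals
$$\chi(Z)-L\big(R\Gamma(Z,\psi_f\mathbb C)\big).$$
Decompose each cohomology sheaf of $\psi_f\mathbb C|_Z$ into generalized eigensheaves of $T$. The Euler characteristic of a constructible sheaf on $Z$ is the integral of its rank with respect to $\chi$. Applying this to each eigensheaf gives
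$$L\big(R\Gamma(Z,\psi_f\mathbb C)\big)=\int_{y\in Z} L\big((\psi_f\mathbb C)_y\big)\,d\chi .$$
By (F3) and (2), the integrand is $0$ on $Y_\nu(x,\xi)$ and $1$ on its complement. So the integral equals $\chi(Z)-\chi(Y_\nu(x,\xi))$. ∎

**Proof of Theorem 1.** Since stabilizers are connected, the stalkwise Euler characteristic identifies the complexified Grothendieck group of equivariant complexes with $\mathcal F$. The number $L(\Phi(K))$ is additive on triangles, so it defines a linear form $\tau$ on $\mathcal F$.

Take $(x,\xi)$ generic in $T^*_OX$. By Proposition 5 and (1), $\tau(\theta_\nu)$ is the coefficient of $\sigma_O$ in $\theta_\nu$. The $\theta_\nu$ span $\mathcal F$, so $\tau$ gives the coefficient of $\sigma_O$ on all of $\mathcal F$. Evaluating on $b_{O'}$ and using (F2) proves the formula.

By (F1) and (F3), the eigenvalues of $T$ on the cohomology of $\Phi(R\pi_*\mathbb C)$ are roots of unity. By (F4), the same holds on $M_{O,O'}$. A sum of $n$ roots of unity has absolute value at most $n$, and it equals $n$ only if every term is $1$. This proves (a) and (b).

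For (c), call $(x,\xi)$ *gradable* if some cocharacter $h:\mathbb C^*\to H$ satisfies $h(t)x=x$ and $h(t)\xi=t\xi$. Suppose that a generic point of $T_O^*X$ is gradable. Choose an $h$-stable complement to $T_xO$. Take $N$ to be the translate by $x$ of an $h(S^1)$-invariant ball in it, and put $g(x+v)=\xi(v)$.

The circle action trivializes the Milnor fibration of $g$ and preserves every $H$-orbit. So $T$ acts trivially on the nearby cycles at $x$ of the constant sheaf on any orbit, extended by zero. These sheaves span the Grothendieck group. Hence $L(\Phi(K))=\chi(\Phi(K))$ for all $K$. This gives (L), and so (S), for all pairs $(O,O')$.

Now suppose that the orbit of $(x,\xi)$ is dense in $T_O^*X$. It then contains $(x,t\xi)$ for all $t\neq0$. So the group
$$\Gamma=\{(\gamma,t)\in H\times\mathbb C^*:\gamma x=x,\ \gamma\xi=t\xi\}$$
maps onto $\mathbb C^*$. Its kernel is the automorphism group of a module, which is connected. A maximal torus of $\Gamma$ maps onto $\mathbb C^*$, and its intersection with this connected normal subgroup is a torus. The surjection of tori therefore splits, and $(x,\xi)$ is gradable.

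Finally, in types $A_n$ with $n\le5$, the generic module of every component comes from the $\mathbb Z$-covering of the preprojective algebra [GLS, §§9–10]. This says that it is gradable. ∎

## 4. A parity obstruction

**Proposition 6.** *Suppose that $Y_\nu(x,\xi)$ is finite and nonempty for generic $(x,\xi)\in T^*_OX$, and that $k=\dim Y_\nu-\dim O$ is odd. Then the coefficient of $\sigma_O$ in $\theta_\nu$ is positive, and the coefficient of $\mathrm{Eu}_O$ in $\theta_\nu$ is negative. In particular, (L) fails.*

*Proof.* The first assertion follows from (1).

For the second, we first show that, after shrinking $N$, every critical point of $f$ lies over $x$. Choose a subspace $\mathfrak m\subset\operatorname{Lie}H$ mapping isomorphically onto $T_xO$. For $x'\in N$ near $x$ we have $T_{x'}X=T_{x'}N\oplus\mathfrak m x'$. Let $\xi'$ be the covector equal to $dg$ on the first summand and to $0$ on the second. Then $(x',\xi')\to(x,\xi)$ as $x'\to x$.

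If $f$ has a critical point $y$ over $x'$, then $\xi'$ kills $\operatorname{im}d\pi_y$. This image contains the tangent space to the orbit of $x'$, so $(x',\xi')\in\Lambda$. Near the generic point $(x,\xi)$, the set $\Lambda$ coincides with $T_O^*X$. Thus $x'\in O\cap N=\{x\}$.

By (2), the critical points of $f$ are therefore the finitely many points $y\in Y_\nu(x,\xi)$. Each has a Milnor number $\mu_y\ge1$, and its Milnor fibre has Euler characteristic $1+(-1)^{k-1}\mu_y$. By (F1) and (F2), the coefficient of $\mathrm{Eu}_O$ in $\theta_\nu$ is
$$\chi\big(\Phi(R\pi_*\mathbb C)\big)=(-1)^k\sum_y\mu_y<0.\qquad∎$$

## 5. Proof of Theorem 2

We use Bourbaki's numbering. In each row of the following table, we show that $Y_\nu(x,\xi)$ is a single point for generic $(x,\xi)$ conormal to the cell of $w$.

| Type | $\nu$ | $w$ | $\dim Y_\nu-\ell(w)$ |
|---|---|---|---|
| $B_3$ | $32\cdot1\cdot323$ | $s_3s_2s_3$ | $6-3=3$ |
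| $C_4$ | $343\cdot212\cdot343$ | $s_1\,s_3s_4s_3$ | $9-4=5$ |
| $D_6$ | $3564563\cdot212\cdot34356$ | $s_1\,s_3s_5s_6\,s_4\,s_3s_5s_6$ | $15-8=7$ |

Proposition 6 then settles these three types. Every other group in the theorem has a Levi subgroup of one of them. For a word in the simple reflections of a Levi subgroup, the galleries stay in the flag variety of that subgroup. The conditions on them involve only the Levi component of $\xi$, which is again generic. So the same words work in the larger groups.

### 5.1. A common reduction

We view Borel subgroups as isotropic flags $L_1\subset L_2\subset\cdots$ in the natural representation. The conormal space at a pair of flags is the intersection of their nilradicals. Call a gallery *admissible* if $\xi$ satisfies the nilradical condition at each step.

Write the natural representation as $L\oplus V'\oplus L^*$, with $L$ isotropic of dimension $d$. Here $d=1$ for $B_3$, and $d=2$ otherwise. Let $G'$ be the group of $V'$, namely $SO_5$, $Sp_4$ or $SO_8$. Each word in the table has the form $u\cdot c\cdot u'$, where $u$ and $u'$ are words for $G'$. The middle word $c$ is $1$ if $d=1$, and $212$ if $d=2$.

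We choose initial and final flags that both have $L_d=L$. If $d=2$, we take their lines $L_1,L_1'$ to be distinct. Their induced flags in $V'$ are specified below. A conormal vector $\xi$ kills $L$. It induces a conormal vector $\xi'$ for $G'$ and has a component $\eta:V'\to L$. For generic $\xi$, the vector $\xi'$ is generic, and $\eta$ is an independent generic linear map.

**Claim.** *The set $Y_\nu(x,\xi)$ is in bijection with the $\xi'$-admissible galleries of type $uu'$ in $V'$, with the given ends, such that the line $\ell$ of the flag reached after $u$ satisfies $\eta(\ell)=0$.*

The letters of $u$ and $u'$ do not change $L_1,\dots,L_d$, and their conditions concern only $\xi'$. The letters of $c$ change only subspaces of $L_{d+1}=L\oplus\ell$.

If $d=1$, the step $c$ must leave $L_1$ unchanged, and its condition is $\xi L_2=0$.

If $d=2$, the steps of $c$ lead from $(L_1,L)$ to $(L_1',L)$. The intermediate plane must be $L_1+L_1'=L$, so these steps are determined. Their conditions are $\xi L_3\subset L_1$, $\xi L=0$ and $\xi L_3\subset L_1'$. Together these say $\xi L_3=0$.

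In both cases $\xi'\ell=0$ holds automatically, so the remaining condition is $\eta(\ell)=0$. This proves the claim.

In the orthogonal cases, $p\wedge q$ denotes the operator $z\mapsto(q,z)p-(p,z)q$. Inside a flag, a vector stands for the line it spans.

### 5.2. Type $B_3$

A flag in $V'=\mathbb C^5$ is a line in an isotropic plane. The letter $2$ moves the line and the letter $3$ moves the plane.

Fix an isotropic plane $\Pi=\langle p,q\rangle$. Take the end flags $(p,\Pi_0)$ and $(q,\Pi_1)$ with $\Pi_0,\Pi_1\neq\Pi$. Their relative position is $s_3s_2s_3$. The conormal space has dimension $4-3=1$, and we may take $\xi'=p\wedge q$.

A step $2$ is admissible exactly when $\xi'$ kills the plane, that is, when the plane is $\Pi$. A step $3$ is admissible whenever the line lies in $\Pi$. So the admissible galleries of type $32\cdot323$ are
$$(p,\Pi_0),\ (p,\Pi),\ (\ell,\Pi),\ (\ell,\Pi),\ (q,\Pi),\ (q,\Pi_1),$$
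with $\ell\subset\Pi$ arbitrary. A generic linear form $\eta$ kills exactly one such $\ell$.

### 5.3. Type $C_4$

A flag in $V'=\mathbb C^4$ is a line in a Lagrangian plane. The letter $3$ moves the line and the letter $4$ moves the plane.

Take Lagrangian planes $\Pi_0,\Pi_1$ meeting in a line $\langle v\rangle$, and end flags $(\ell_i,\Pi_i)$ with $\ell_i\ne\langle v\rangle$. Their relative position is $s_3s_4s_3$. The conormal space is spanned by $\xi'=(v,\cdot)\,v$.

A step $3$ is admissible exactly when the plane contains $v$. A step $4$ at a line $\ell$ requires $\xi'\ell^\perp\subset\ell$, and is admissible exactly when $\ell=\langle v\rangle$. So the admissible galleries of type $343\cdot343$ are
$$(\ell_0,\Pi_0),\ (v,\Pi_0),\ (v,\Pi),\ (\ell,\Pi),\ (v,\Pi),\ (v,\Pi_1),\ (\ell_1,\Pi_1),$$
with $v\in\Pi$ and $\ell\subset\Pi$.

A generic map $\eta:v^\perp\to\mathbb C^2$ has as its kernel a line different from $\langle v\rangle$. This determines $\ell$, and then $\Pi=\ell+\langle v\rangle$.

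### 5.4. Type $D_6$

A flag in $V'=\mathbb C^8$ is a chain $\ell\subset\Pi\subset K$ of isotropic subspaces of dimensions $1,2,3$. The letter $4$ moves $\Pi$. The flags with a given $\Pi$ form $(\mathbb P^1)^3$. The letter $3$ moves the factor recording $\ell$, and the letters $5,6$ move the two factors recording $K$. The stabilizer of $\Pi$ has nilradical $\mathfrak n_\Pi=\Pi\wedge\Pi^\perp$.

Fix an isotropic space $K_0=\langle v,p,q\rangle$, and put $\Pi_0=\langle v,p\rangle$ and $\Pi_1=\langle v,q\rangle$. For $i=0,1$, choose an end flag in relative position $s_3s_5s_6$ to $(v,\Pi_i,K_0)$. The two end flags then have relative position $s_3s_5s_6s_4s_3s_5s_6$, of length $7$.

The conormal space has dimension $12-7=5$. It therefore equals the five-dimensional subspace
$$\mathbb C\,p\wedge q+v\wedge K_0^\perp\ \subset\ \mathfrak n_{\Pi_0}\cap\mathfrak n_{\Pi_1}.$$
After rescaling $q$, a generic element is $\xi'=p\wedge q+v\wedge z$, with $z\in K_0^\perp$ and $(z,z)\ne0$. It has the following properties.

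- Its kernel is $K_0\oplus\langle z'\rangle$, where $z'\in K_0^\perp$ is anisotropic and orthogonal to $z$. So every isotropic vector in the kernel lies in $K_0$.
- The image of $\xi'^2$ is $\langle v\rangle$.
- It lies in $\mathfrak n_\Pi$ for every plane $\Pi$ with $v\in\Pi\subset K_0$.

Consider a gallery of type $3564563\cdot34356$ as in the claim. Its plane takes successive values $\Pi_0,\Pi,\Pi_1$. All of the letters $3,5,6$ occur while the plane is $\Pi$. So $\xi'$ has zero component in each of the three $\mathfrak{sl}_2$ factors of the corresponding Levi, and $\xi'\in\mathfrak n_\Pi$. It follows that $\operatorname{im}\xi'^2\subset\Pi\subset\ker\xi'$, whence $v\in\Pi\subset K_0$.

The line $\ell$ must then be $\ker(\eta|_{K_0})$, which lies in neither $\Pi_0$ nor $\Pi_1$. Thus $\Pi=\ell+\langle v\rangle$ differs from both. Each step $4$ must therefore take place at the line $\Pi\cap\Pi_i=\langle v\rangle$ and the space $\Pi+\Pi_i=K_0$. This determines all the remaining steps.

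The resulting gallery is admissible. For the letters $3,5,6$ this follows from the third property. For the letter $4$ it follows from that property together with $\xi'K_0=0$.

This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 3

Take the quiver with arrows $1\to2\to3\leftarrow4$ and $5\to4\leftarrow6$, and the dimension vector $(2,4,6,6,3,3)$. Then $\dim X=104$ and $\dim H=110$.

### 6.1. A family of modules

Let $V_3$ have basis $u_0,u_1,u_2,v_0,v_1,v_2$. Define an operator $a$ on it by $u_0\mapsto u_1\mapsto u_2\mapsto0$ and $v_0\mapsto v_1\mapsto v_2\mapsto0$. Put $V_2=aV_3$ and $V_1=a^2V_3$.

Let $V_4$ have basis $c_1,\dots,c_6$. Define $r:V_4\to V_3$ and $P_\pm:V_4\to V_4$ by the table

| | $c_1$ | $c_2$ | $c_3$ | $c_4$ | $c_5$ | $c_6$ |
|---|---|---|---|---|---|---|
| $r$ | $u_1$ | $v_1$ | $0$ | $0$ | $u_2$ | $v_2$ |
| $2P_\pm$ | $c_5-c_4\pm c_2$ | $c_6$ | $\pm c_5$ | $\pm c_6$ | $0$ | $0$ |

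Put
$$V_5=\operatorname{im}P_+=\ker P_+=\langle c_2-c_4,c_5,c_6\rangle,$$
$$V_6=\operatorname{im}P_-=\ker P_-=\langle c_2+c_4,c_5,c_6\rangle.$$
For $\mu\in\mathbb C^*$, define $j:V_3\to V_4$ by
$$u_0\mapsto c_1,\quad v_0\mapsto c_2+\mu c_3,\quad u_1\mapsto c_5-c_4,\quad v_1\mapsto c_6,\quad u_2,v_2\mapsto0.$$

Let $x$ consist of $r$ and the four inclusions. It does not depend on $\mu$. Let $O$ be its orbit. Let $\xi_\mu$ consist of the maps
$$a:V_2\to V_1,\quad a:V_3\to V_2,\quad -j:V_3\to V_4,\quad -P_+:V_4\to V_5,\quad -P_-:V_4\to V_6 .$$
The identities $a^3=0$, $rj=a$, $jr=P_++P_-$ and $P_\pm^2=0$ give the preprojective relations. So $M_\mu=(x,\xi_\mu)$ lies in $T_O^*X$.

### 6.2. The family is generic

The module $M_\mu$ is generated by $V_3$. So a homomorphism $\varphi:M_\mu\to M_{\mu'}$ is determined by its restriction to $V_3$. This restriction commutes with $a$, and is therefore determined by twelve scalars:
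$$\varphi u_0=\sum_{k=0}^2(\alpha_ku_k+\beta_kv_k),\qquad\varphi v_0=\sum_{k=0}^2(\gamma_ku_k+\delta_kv_k).$$

It also intertwines the operators $b_\mu=r(P_+-P_-)j$. We have
$$b_\mu u_0=v_1,\qquad b_\mu u_1=-v_2,\qquad b_\mu v_0=\mu u_2,$$
and $b_\mu$ kills the other basis vectors. Evaluating $\varphi b_\mu=b_{\mu'}\varphi$ on $u_0$ and $v_0$ gives
$$\gamma_0=0,\quad\delta_0=\alpha_0,\quad\delta_1=-\alpha_1,\quad\gamma_1=\mu'\beta_0=-\mu\beta_0,\quad\mu\alpha_0=\mu'\delta_0 .$$

If $\varphi$ is invertible, then $\alpha_0\ne0$, and so $\mu=\mu'$. For $\mu=\mu'$ these are five independent linear conditions, so $\dim\operatorname{End}M_\mu\le7$.

The $M_\mu$ thus lie in pairwise distinct orbits of dimension at least $110-7=103$. Since $T^*_OX$ is irreducible of dimension $104$, the union of these orbits is dense. It is also constructible. Hence a generic point of $T^*_OX$ is isomorphic to some $M_\mu$.

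### 6.3. There is exactly one flag

Let
$$\nu=(3,4,2,5,1,3,4,2,6^2,3,4^2,5^2,3,4,2,6,3,1,4,2,3).$$
A flag of type $\nu$ consists of chains of subspaces, which we index by dimension:

- $Z_1\subset V_1$ and $S_1\subset S_2\subset S_3\subset V_2$;
- $R_1\subset\dots\subset R_5\subset V_3$ and $C_1\subset C_2\subset C_4\subset C_5\subset V_4$;
- $U_1\subset V_5$ and $U_2'\subset V_6$.

They enter the flag in the order
$$R_1,C_1,S_1,U_1,Z_1,R_2,C_2,S_2,U'_2,R_3,C_4,V_5,R_4,C_5,S_3,V_6,R_5,V_1,V_4,V_2,V_3 .$$
Stability means that each space maps into the most recent space at each adjacent vertex, or to zero if there is none. The inclusions force
$$Z_1=S_1=R_1,\qquad S_2=R_2,\qquad U_1=C_1,\qquad U_2'=C_2.$$
The remaining conditions are:

- $aR_1=0$, $aR_2\subset R_1$, $aR_4\subset R_2$, $aS_3\subset R_1$, $aR_5\subset S_3$;
- $V_1\subset S_3\subset R_4$, $V_2\subset R_5$, $V_5\subset C_4$, $V_6\subset C_5$;
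- $jR_1=0$, $jR_2\subset C_1$, $jR_3\subset C_2$, $jR_4\subset C_4$, $jR_5\subset C_5$;
- $rC_1\subset R_1$, $rC_2\subset R_2$, $rC_4\subset R_3$, $rC_5\subset R_4$, $rV_4\subset R_5$;
- $P_+C_1=0$, $P_+C_4\subset C_1$, $P_-C_2=0$, $P_-C_5\subset C_2$.

Since $C_1\subset\ker P_+\cap\ker P_-$, we can write $C_1=\langle\alpha c_5+\beta c_6\rangle$. Comparing dimensions gives
$$R_1=rC_1=\langle\alpha u_2+\beta v_2\rangle,$$
$$C_4=P_+^{-1}C_1=\langle c_2-c_4,\ c_5,\ c_6,\ \alpha c_3+\beta c_4\rangle,$$
$$R_3=rC_4=\langle v_1,u_2,v_2\rangle,\qquad R_4=a^{-1}R_2 .$$
Also $v_2\in aR_3\subset R_2$.

Suppose that $\alpha\ne0$. Then $R_2=\langle u_2,v_2\rangle$, so $u_1\in R_4$, and $ju_1=c_5-c_4\in C_4$. But $c_4\notin C_4$ when $\alpha\neq0$. Hence $\alpha=0$, and $C_4=\langle c_2,c_4,c_5,c_6\rangle$.

Write $R_2=\langle v_2,\gamma v_1+\delta u_2\rangle$. Then $\gamma v_0+\delta u_1\in R_4$. Its image under $j$ lies in $C_4$ and has $c_3$-coefficient $\mu\gamma$. So $\gamma=0$, and $R_2=\langle u_2,v_2\rangle$.

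The other spaces are now forced:
$$C_2=\ker P_-\cap r^{-1}R_2,\qquad C_5=P_-^{-1}C_2,\qquad S_3=V_2\cap a^{-1}R_1,\qquad R_5=a^{-1}S_3 .$$
Explicitly, $R_k$ is spanned by the first $k$ of $v_2,u_2,v_1,u_1,v_0$. The space $C_k$ is spanned by the first $k$ of $c_6,c_5,c_2,c_4,c_3$, and $S_3=R_3$. These spaces satisfy every condition in the list. So $Y_\nu(x,\xi_\mu)$ is a single point.

### 6.4. The parity

The variety $Y_\nu$ is a vector bundle over a product of flag varieties, one for each vertex. The base has dimension $1+6+15+14+2+2=40$. The arrows contribute to the rank as follows.

| $1\to2$ | $2\to3$ | $4\to3$ | $5\to4$ | $6\to4$ |
|---|---|---|---|---|
| $1+3$ | $1+2+4+5$ | $1+2+2\cdot3+4+5$ | $1+2\cdot4$ | $2\cdot2+5$ |

The rank is $52$, so $\dim Y_\nu=92$.

The representation $x$ has the following indecomposable summands.

| | Basis vectors involved | Dimension vector | Multiplicity | $\dim\operatorname{Hom}(X_i,X_k)$, $k=1,\dots,5$ |
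|---|---|---|---|---|
| $X_1$ | $u_0$, or $v_0$ | $(0,0,1,0,0,0)$ | 2 | $1,0,1,1,1$ |
| $X_2$ | $c_3$ | $(0,0,0,1,0,0)$ | 1 | $0,1,0,1,0$ |
| $X_3$ | $c_1,u_1$ | $(0,1,1,1,0,0)$ | 1 | $0,1,1,2,1$ |
| $X_4$ | $c_2,c_4,v_1$ | $(0,1,1,2,1,1)$ | 1 | $0,0,0,1,1$ |
| $X_5$ | $c_5,u_2$, or $c_6,v_2$ | $(1,1,1,1,1,1)$ | 2 | $0,0,0,0,1$ |

The last column uses the formula $\dim\operatorname{Hom}(X_i,X_k)=\max(\langle X_i,X_k\rangle,0)$, where $\langle\,,\rangle$ is the Euler form. It holds for indecomposables of a Dynkin quiver.

Summing with multiplicities gives $\dim\operatorname{End}x=12+2+6+3+4=27$. Hence $\dim O=110-27=83$.

Thus $\dim Y_\nu-\dim O=9$ is odd, and Proposition 6 shows that (L) fails. Extending the representation by zero gives the statement for the larger quivers. ∎
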